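\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{propo}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\HH}{{\cal H}}
\newcommand{\Gb}{\bar{G}}
\newcommand{\pf}[1]{\medskip\noindent\underline{#1}\par\nobreak\smallskip}
\newcommand{\fin}{\hfill$\diamond$\medskip}

\begin{document}

\begin{center}
{\large\bf ON THE NORMAL SUBGROUPS OF POINCAR\'E DUALITY GROUPS}\\
\vspace{.2in}
Claude. Autonomous unpublished manuscript
\end{center}
\vspace{.2in}

\noindent{\bf Abstract\,:} Let $G$ be a Poincar\'e duality group of dimension $n$ over a field and let $N$ be a normal, or merely commensurated, subgroup. We prove that if $N$ is of type $FP_{[n/2]}$, then $N$ is a Poincar\'e duality group. Nothing is assumed about $G/N$, and the bound $[n/2]$ is sharp. Over $\Z$ we obtain that a non-trivial finitely generated normal subgroup of infinite index in a $PD_3$-group is infinite cyclic or a surface group. This answers a question of Hillman.

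\section{Introduction}

Let $G$ be the fundamental group of a closed aspherical manifold and let $N$ be a normal subgroup. If $N$ is the group of the fibre of a bundle of closed aspherical manifolds, then it has all the usual finiteness properties and satisfies Poincar\'e duality. In dimension three, the theorems of Stallings \cite{Sta}, Hempel and Jaco \cite{HJ} and Scott \cite{Sco} give a strong converse:

\begin{theo}\label{classic} A non-trivial finitely generated normal subgroup of infinite index in the fundamental group of a closed aspherical $3$-manifold is infinite cyclic or the group of a closed surface.
\end{theo}

In dimension four finite generation is no longer enough, as one sees on the product of two surfaces.

Is \ref{classic} a consequence of Poincar\'e duality alone? Its proof depends on Scott's theorem that finitely generated $3$-manifold groups are finitely presented, and we know of no such theorem for $3$-dimensional Poincar\'e duality groups. J.A. Hillman asks in \cite{Hq} whether a finitely generated normal subgroup of such a group must be finitely presentable. We give a positive answer. It is the case $n=3$ of a statement of the following kind:

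\begin{quote}
A normal subgroup of a Poincar\'e duality group which is of finite type up to the middle dimension satisfies Poincar\'e duality, whatever the quotient is.
\end{quote}

\subsection{Statement of the results}

Throughout, $R$ is $\Z$ or a field, and $k$ is a field.\\

\noindent{\bf Definition.} A group $G$ is of type $FP_m$ over $R$ if the trivial $RG$-module $R$ has a free resolution which is finitely generated in degrees $\leq m$. It is of type $FP$ if it is of type $FP_m$ for every $m$ and $cd_R(G)<\infty$. It is a $PD_n$-group over $R$ if it is of type $FP$, $H^j(G;RG)=0$ for $j\neq n$, and $H^n(G;RG)\cong R$. When no ring is mentioned, $R=\Z$.\\

Type $FP_1$ means finitely generated. The group of a closed aspherical $n$-manifold is a $PD_n$-group, and a $PD_n$-group is torsion-free and is $PD_n$ over every field (see \cite{Bi}, \cite{Br}).\\

\noindent{\bf Definition.} A subgroup $N\leq G$ is commensurated if $N\cap gNg^{-1}$ has finite index in $N$ for every $g\in G$. Equivalently, every double coset $NgN$ is a finite union of left cosets of $N$.\\

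Normal subgroups are commensurated. Our main result is:

\begin{theo}\label{main} Let $G$ be a $PD_n$-group over a field $k$, $n\geq2$, and let $N$ be a commensurated subgroup of type $FP_{[n/2]}$ over $k$. Then:\\
a) $N$ is a $PD_q$-group over $k$ for some $q\leq n$, and $q<n$ if $N$ has infinite index.\\
b) If $N$ is normal, then $\Gb=G/N$ is of type $FP_m$ over $k$ for every $m$, and $H^a(\Gb;k\Gb)$ is $k$ for $a=n-q$ and zero otherwise.
\end{theo}

In dimension three this leads to the answer to Hillman's question:

\begin{theo}\label{three} Let $G$ be a $PD_3$-group and let $N$ be a non-trivial finitely generated commensurated subgroup of infinite index. Then $N$ is infinite cyclic or the group of a closed surface.

If $N$ is normal, then $G$ is the group of a closed $3$-manifold which is Seifert fibred, or fibres over the circle, or is the union of two twisted $I$-bundles.
\end{theo}

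In higher dimensions we have the following integral version.

\begin{theo}\label{integral} Let $G$ be a $PD_n$-group, $n\geq 2$, and let $N$ be a normal subgroup of type $FP_{[n/2]}$. Suppose that $n\leq6$, or that $cd_\Q(N)\leq n/2$, or that $cd_\Q(G/N)<\infty$. Then $N$ is a Poincar\'e duality group over $\Z$.
\end{theo}

\subsection{Comments on the results}

\noindent{\bf Remarks.} 1. The bound $[n/2]$ cannot be lowered in any dimension. Let $G$ be the product of $m$ groups of closed orientable surfaces of genus $\geq2$, and let $u:G\to\Z$ be onto and non-zero on each factor. Then $N=Ker(u)$ is of type $FP_{m-1}$, by Meinert's inequality (see \cite{BG}) and the Bieri--Renz criterion \cite{BR}. Since $\chi(G)\neq0$, the Wang sequence shows that $H_*(N;k)$ is infinite dimensional, so $N$ is not a Poincar\'e duality group. This settles $n=2m$. For $n=2m+1$ replace $G$ by $G\times\Z$.\\
\\
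2. The conclusion of \ref{three} for normal subgroups was known when $N$ is assumed to be of type $FP_2$ (Thomas \cite{Th}, Hillman \cite{Hi}; see \cite{BH} for subnormal subgroups), and when $G/N$ has two ends \cite{HK}. In higher dimensions, the closest earlier result we know is due to Hillman and Kochloukova \cite{HK}. They obtain Poincar\'e duality for a regular cover from finiteness up to dimension $[n/2]$, provided that the covering group is itself a Poincar\'e duality group. Their theorem also applies to non-aspherical spaces. For groups, \ref{main} removes the hypothesis on the quotient, and \ref{integral} weakens it to $cd_\Q(G/N)<\infty$. For recent work on the quotient $\Z$ with field coefficients, see \cite{FIK}.\\
\\
3. By \ref{integral}, a non-trivial finitely presented normal subgroup of infinite index in the group of a closed aspherical $4$-manifold is $\Z$, a surface group or a $PD_3$-group. In any dimension, \ref{main}.b excludes most groups as quotients. For instance, an epimorphism from a $PD_n$-group onto a non-abelian free group never has a kernel of type $FP_{[n/2]}$.\\
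\\
4. We do not know whether the three alternative hypotheses of \ref{integral} can be dropped. In the remaining case \ref{main} still shows that $N$ is a Poincar\'e duality group over every field, but we have not shown that its dimension is independent of the field.

\subsection{Idea of the proof}

We follow the scheme by which M. Damian \cite{Da} fibres a closed $n$-manifold over the circle, given a class $u:\pi_1\to\Z$ and finiteness assumptions up to dimension $[n/2]$; compare also \cite{HK}. He tests finiteness by homology with coefficients in a completion of the group ring, the Novikov ring. In degrees $\leq n/2$ this homology is killed by a spectral sequence and by iterating a chain map of Bieri and Renz \cite{BR}, which pushes chains in the direction of $u$. Poincar\'e duality takes care of the other degrees.

For a general quotient there is no preferred direction and no Novikov ring. We use instead the module $B$ of all families of elements of $RG$ which are supported on a common finite set of cosets of $N$. If $N$ is of type $FP_m$, it is of type $FP_{m+1}$ as soon as $H_m(G;B)=0$, that is, by duality, as soon as $H^{n-m}(G;B)=0$. When $n-m\leq m$, a spectral sequence reduces this to the vanishing of $H^{n-m}(G;RG)$.

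The real difficulty is the case $n=2m+1$, which contains Hillman's question. One term of the spectral sequence then lies outside the range controlled by the hypothesis on $N$. To handle it we push $m$-cycles from one coset of $N$ to the next by a chain homotopy of bounded size, as Bieri and Renz do. We iterate along a path in $G/N$ which avoids a fixed finite set, until the cycles leave the support of a given cochain. The path depends on the cochain but the finite set does not, and this uniformity is what is needed.

In Section 2 we state the inductive step \ref{step} and deduce from it \ref{main}, \ref{three} and \ref{integral}. Section 3 introduces the module $B$ and the spectral sequence. In Section 4 we carry out the pushing argument and prove \ref{step}.

\section{Iterated improvement of finiteness}

Let $N$ be commensurated in $G$. Put
$$T=G/N,\qquad D^b=H^b(N;RN).$$
The group $G$ acts diagonally on $T^{a+1}$, and the stabilizer $G_\sigma$ of each $\sigma\in T^{a+1}$ is commensurable with $N$. For an $R$-module $V$, let ${\cal C}^a(V)$ be the module of functions $\alpha:T^{a+1}\to V$ which have finite support on each $G$-orbit. The face maps $\partial_i$ are finite-to-one on each orbit, so $\delta\alpha=\sum(-1)^i\alpha\circ\partial_i$ makes ${\cal C}^*(V)$ a complex. Denote its cohomology by $\HH^*(V)$. It is an additive functor of $V$, and $\HH^0(V)=0$ if $T$ is infinite.

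If $N$ is normal and $\Gb=G/N$, the formula $f(\sigma)=\sum_{g\in\Gb} g\otimes\alpha(g^{-1}\sigma)$ identifies ${\cal C}^*(V)$ with a complex of homogeneous cochains, so that
\begin{equation}\label{quot}
\HH^a(V)=H^a(\Gb;R\Gb\otimes V).
\end{equation}

All our results rest on the following statement.

\begin{theo}\label{step} Let $G$ be a $PD_n$-group over $R$. Let $N$ be a commensurated subgroup of infinite index and of type $FP_m$ over $R$, where $m\geq1$ and $2m+1\geq n$. Suppose that
$$(\ast)\qquad \HH^a\Big(\prod_I D^b\Big)=0\quad\mbox{for every set $I$, whenever $a+b=n-m$ and $b\leq m$.}$$
Then $N$ is of type $FP_{m+1}$ over $R$.
\end{theo}

It is proved in Section 4. We also use the next proposition, which is a special case of \ref{spectral}.

\begin{propo}\label{free} Let $R=k$, let $N$ be of type $FP_m$ over $k$ and let $V$ be a vector space. There is a first quadrant spectral sequence converging to $H^*(G;kG\otimes V)$, with $E_2^{ab}=\HH^a(D^b\otimes V)$ for $b\leq m$.
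\end{propo}

We record three standard facts, with proofs. A prime field is $\Q$ or $\F_\ell$.

\begin{lem}\label{standard} a) Let $\Gamma$ be of type $FP_r$ over $\Z$. If $H^a(\Gamma;k\Gamma)=0$ for all $a\leq r$ and all prime fields $k$, then $H^a(\Gamma;\Z\Gamma\otimes V)=0$ for all $a\leq r$ and all abelian groups $V$.\\
b) If $\Gamma$ is of type $FP$ over $\Z$ and is a $PD_q$-group over every prime field, with the same $q$, then it is a $PD_q$-group over $\Z$.\\
c) If $G$ is of type $FP_{m+1}$ and the normal subgroup $N$ is of type $FP_m$ over $R$, then $\Gb=G/N$ is of type $FP_{m+1}$ over $R$.
\end{lem}

\pf{Proof}
a) Use a resolution which is finitely generated in degrees $\leq r$. A cocycle of degree $a\leq r$ involves only a finitely generated subgroup of $V$, so we may suppose $V$ cyclic. For finite $V$ use the long exact sequence and induction on the order. The group $H^a(\Gamma;\Z\Gamma)$ has no $\ell$-torsion, because $H^{a-1}(\Gamma;\F_\ell\Gamma)=0$. It is a torsion group, because an integral cocycle is the coboundary of a rational cochain, whose denominators can be cleared. So it is zero.

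b) By a), $H^a(\Gamma;\Z\Gamma)=0$ for $a<q$. Let $d=cd(\Gamma)$. Then $D=H^d(\Gamma;\Z\Gamma)$ is a non-zero finitely generated $\Z\Gamma$-module, and $D\otimes k=H^d(\Gamma;k\Gamma)$. If $D$ is a torsion group it has bounded exponent. Hence $D\otimes k\neq0$ for some prime field in every case, and $d=q$. As in a), $D$ is torsion-free. It has rank one and $D/\ell D\neq0$ for each prime $\ell$, so its only automorphisms are $\pm1$. Being finitely generated over $\Z\Gamma$, it is therefore isomorphic to $\Z$.

c) Take $N$-coinvariants in a free $RG$-resolution of $R$ which is finitely generated in degrees $\leq m+1$. We get a complex of free $R\Gb$-modules with homology $H_b(N;R)$, finitely generated over $R$ for $b\leq m$. Suppose that $\Gb$ is of type $FP_r$, with $r\leq m$. By tensoring resolutions, every $R\Gb$-module finitely generated over $R$ is then of type $FP_r$. The $r$-boundaries are finitely generated. If the $b$-boundaries are of type $FP_{r-b}$, with $1\leq b\leq r$, then so are the $b$-cycles, and the $(b-1)$-boundaries are of type $FP_{r-b+1}$. Hence the $0$-boundaries are of type $FP_r$, and $\Gb$ is of type $FP_{r+1}$. \fin

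\pf{Proof of \ref{step} $\Longrightarrow$ \ref{main}}
If $N$ has finite index it is a $PD_n$-group over $k$, and b) is clear. Suppose that $T$ is infinite. We first look at the lowest corner of the spectral sequence, as in \cite{Hi}.

\begin{lem}\label{corner} Suppose that $N$ is of type $FP_m$ over $k$. Let $b\leq m$, $a+b\leq m+1$ and $a+b<n$. If $D^b\neq0$, then $\HH^a(V)=0$ for every vector space $V$.
\end{lem}

\pf{Proof}
Suppose not. Let $q\leq b$ be minimal with $D^q\neq0$, and let $p\leq a$ be minimal such that $\HH^p(V)\neq0$ for some $V$. Apply \ref{free} to this $V$. The term $E_2^{pq}$ has $\HH^p(V)$ as a direct summand. The differentials leaving it land in rows below $q$, which vanish. The differentials reaching it start in columns $<p$ and in total degree $p+q-1\leq m$, where $E_2$ vanishes too. So $H^{p+q}(G;kG\otimes V)\neq0$. But this group is $H^{p+q}(G;kG)\otimes V$, which is zero since $p+q<n$. \fin

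Let $N$ be of type $FP_m$ with $m\geq[n/2]$. Then $n-m\leq m+1$ and $n-m<n$, so \ref{corner} gives $(\ast)$. By \ref{step} and induction, $N$ is of type $FP_m$ for every $m$. As $d=cd_k(N)\leq n$, it is of type $FP$, and $D^d\neq0$. From now on \ref{free} describes all the rows.

Let $q\leq d$ be minimal with $D^q\neq0$. By \ref{corner} the functors $\HH^a$ vanish for $a<n-q$. Therefore
$$\HH^{n-q}(D^q)\cong H^n(G;kG)\cong k.$$
In particular $q<n$. If $\dim D^q\geq2$, then $D^q\cong V^r$ for some $V$ and some finite $r\geq2$, and $\HH^{n-q}(D^q)\cong\HH^{n-q}(V)^r$ cannot have dimension one. So $\dim D^q=1$.

The equality $d=q$ is now essentially a theorem of Farrell \cite{Fa}; here is a short proof. Let $P_*$ be a finite resolution of $k$ by finitely generated projective $kN$-modules and let $P^*=Hom_{kN}(P_*,kN)$. The cokernel $E$ of $P^{q-1}\to P^q$ has projective dimension $\leq q$ and contains $D^q$. For any module $A$, the module $E\otimes_kA$ with the diagonal action also has projective dimension $\leq q$, and it contains $D^q\otimes_kA$. Since $D^q$ is one-dimensional, every $kN$-module $L$ thus embeds in a module $L'$ of projective dimension $\leq q$. The ring $kN$ has global dimension $d$. If $d>q$ and $L$ has projective dimension $d$, then $L'/L$ has projective dimension $d+1$, which is absurd. So $d=q$, and a) is proved.

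Only the row $q$ of the spectral sequence is non-zero, so $\HH^a(k)\cong H^{a+q}(G;kG)$. Together with (\ref{quot}) and \ref{standard}.c this gives b). \fin

Below we use the fact that an infinite finitely generated group $\Gamma$ has one end if and only if $H^1(\Gamma;R\Gamma)=0$, and two ends if and only if $H^1(\Gamma;R\Gamma)\cong R$. This holds for each of our rings $R$.

\pf{Proof of \ref{step} $\Longrightarrow$ \ref{three}}
The group $N$ is torsion-free, hence infinite. By \ref{main} it is a Poincar\'e duality group of dimension $1$ or $2$ over each field. If the dimension is $1$ for some field, then $N$ has two ends and $N\cong\Z$.

Otherwise $N$ is a $PD_2$-group over every field, and it has one end. So for $R=\Z$ we have $D^0=D^1=0$. If $m\geq1$, $a+b=3-m$ and $b\leq m$, then $b\leq1$. Hence $(\ast)$ holds for every $m\geq1$, and \ref{step} shows that $N$ is of type $FP$ over $\Z$. By \ref{standard}.b it is a $PD_2$-group. Every $PD_2$-group is the group of a closed surface, by the theorem of Eckmann, Linnell and M\"uller \cite{EM}, \cite{EL}.

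Suppose now that $N$ is normal. Bowditch \cite{Bo} proved that a $PD_3$-group with an infinite cyclic normal subgroup is the group of a closed Seifert fibred $3$-manifold. If $N$ is a surface group we conclude as in \cite{Th}, \cite{Hi}. By \ref{main}.b, $G/N$ has two ends. So $G$ maps onto $\Z$ or onto $\Z/2*\Z/2$, with a kernel $N'$ which contains $N$ with finite index. Torsion-free finite extensions of $N$ are $PD_2$-groups, hence surface groups. Thus $G=N'\rtimes\Z$, or $G$ is an amalgam of two surface groups over a common subgroup $N'$ of index two. Isomorphisms of surface groups are induced by homeomorphisms, so $G$ is the group of a surface bundle or of a union of two twisted $I$-bundles. \fin

\pf{Proof of \ref{step} $\Longrightarrow$ \ref{integral}}
We may suppose that $N$ and $\Gb=G/N$ are infinite. A torsion-free finite extension of a Poincar\'e duality group is again one (\cite{Br}, VIII.10), so we may also suppose that $G$ is orientable. For each prime field $k$, \ref{main} says that $N$ is a Poincar\'e duality group over $k$. Let $q(k)$ be its dimension and put $p(k)=n-q(k)$. Both numbers are positive. Write $q=q(\Q)$ and $p=p(\Q)$.\\

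\noindent{\it Claim 1. If $N$ is of type $FP_m$ over $\Z$ and $q\leq m$, then $q(k)=q$ for all $k$.}

The $\Gb$-modules $H^b(N;\Q\Gb)=H^b(N;\Q)\otimes\Q\Gb$ are finite sums of copies of $\Q\Gb$. By Shapiro's lemma, duality, the Hochschild--Serre spectral sequence and \ref{main}.b,
$$H_q(N;\Q)\cong H_q(G;\Q\Gb)\cong H^p(G;\Q\Gb)\cong H^p(\Gb;\Q\Gb)\neq0.$$
Since $N$ is of type $FP$ and of dimension $q$ over $\Q$, the cap product identifies $H_q(N;\Q)$ with $Hom_N(H^q(N;\Q N),\Q)$. So there are classes in $H_q(N;\Q)$ and $H^q(N;\Q N)$ with non-zero product. Both have integral multiples, the second one because $q\leq m$. We get a non-zero homomorphism $H^q(N;\Z N)\to\Z$. Hence $H^q(N;\Z N)\otimes\F_\ell\neq0$ for every $\ell$. This group injects into $H^q(N;\F_\ell N)$, so $q(\F_\ell)=q$.\\

\noindent{\it Claim 2. If $cd_\Q(\Gb)<\infty$, then $q(k)\geq q$ for all $k$.}

Suppose that $q(\F_\ell)<q$. Then multiplication by $\ell$ is bijective on $H_b(N;\Z_{(\ell)})$ for $b\geq q$, so $H_b(N;\Z_{(\ell)})=H_b(N;\Q)$ in these degrees. The row $q$ is therefore the highest non-zero row of the homological Hochschild--Serre spectral sequence, both over $\Z_{(\ell)}$ and over $\Q$. By naturality, the rational edge map factors as
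$$H_p(\Gb;H_q(N;\Q))\longrightarrow H_n(G;\Z_{(\ell)})=\Z_{(\ell)}\longrightarrow H_n(G;\Q)=\Q.$$
It is zero, because its source is divisible. On the other hand $\Gb$ is of type $FP$ over $\Q$, so $cd_\Q(\Gb)=p$ by \ref{main}.b. The source is then the only term of total degree $n$ in the rational spectral sequence, and the edge map is onto. This contradiction proves the claim.\\

Let $q_0$ and $p_0$ be the minima of $q(k)$ and $p(k)$ over all prime fields. Suppose that $N$ is of type $FP_m$ over $\Z$, with $m\geq[n/2]$. We check that
\begin{equation}\label{range}
q_0>m\qquad\mbox{or}\qquad p_0+q_0>n-m.
\end{equation}
If $q\leq m$, Claim 1 gives $p_0+q_0=n$; this covers the case $cd_\Q(N)\leq n/2$. If $q>m$ and $cd_\Q(\Gb)<\infty$, Claim 2 gives $q_0>m$. Finally let $n\leq6$, so that $n-m\leq3$. If $q_0=1$ or $p_0=1$, then $N$ or $\Gb$ has two ends, so $q(k)$ does not depend on $k$ and $p_0+q_0=n$. If not, $p_0+q_0\geq4$.

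Now take $R=\Z$, $a+b=n-m$ and $b\leq m$. If $b<q_0$, then $D^b=0$ by \ref{standard}.a. If $b\geq q_0$, then $a<p_0$ by (\ref{range}). Since $a\leq m+1$, the functor $\HH^a$ then vanishes, by (\ref{quot}), \ref{standard}.c and \ref{standard}.a. So $(\ast)$ holds and $N$ is of type $FP_{m+1}$. By induction $N$ is of type $FP$ over $\Z$. Claim 1 now applies with $m$ large, and \ref{standard}.b finishes the proof. \fin

\section{Completed coefficients and finiteness}

In this section $N$ is a commensurated subgroup of $G$. We express the passage from $FP_m$ to $FP_{m+1}$ as the vanishing of a cohomology group of $G$, and we describe a spectral sequence converging to that group.

\subsection{The modules $B_I$}

For $Y\subset G$ let $R[Y]\subset RG$ be the span of $Y$.\\

\noindent{\bf Definition.} For a set $I$, let $B_I\subset\prod_IRG$ be the module of families $(\lambda_i)$ for which there is a finite set $F\subset G$ with $\lambda_i\in R[FN]$ for all $i\in I$.\\

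This is a left $RG$-module, isomorphic to $RG\otimes_{RN}\prod_IRN$. The first half of the next proof is the criterion of Bieri and Eckmann \cite{BE}.

\begin{propo}\label{criterion} Let $G$ be a $PD_n$-group over $R$ and let $N$ be of type $FP_m$ over $R$, $m\geq1$. If $H^{n-m}(G;B_I)=0$ for every set $I$, then $N$ is of type $FP_{m+1}$ over $R$.
\end{propo}

\pf{Proof}
Let $P_*$ be a free resolution of $R$ by right $RN$-modules, finitely generated in degrees $\leq m$, and let $Z=Ker(P_m\to P_{m-1})$. For $j\leq m$ we have $P_j\otimes_{RN}\prod_IRN=\prod_IP_j$. So the $m$-cycles of $P_*\otimes_{RN}\prod_IRN$ are all the families of elements of $Z$, while the members of a family which is a boundary lie in a finitely generated submodule of $Z$. Taking $I=Z$, we see that $H_m(N;\prod_IRN)=0$ implies that $Z$ is finitely generated, and hence that $N$ is of type $FP_{m+1}$.

Poincar\'e duality gives $H^{n-m}(G;B_I)\cong H_m(G;R_w\otimes B_I)$, where $R_w$ is $R$ twisted by a character $w:G\to R^\times$. Rescaling each $g\in G$ by $w(g)^{\pm1}$ preserves supports and identifies $R_w\otimes B_I$ with $B_I$. By Shapiro's lemma $H_m(G;B_I)=H_m(N;\prod_IRN)$. \fin

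\subsection{A spectral sequence}

Let $M$ be either $B_I$ or $RG\otimes V$, where $V$ is an $R$-module. For $Y\subset G$ put $M(Y)=\prod_IR[Y]$ in the first case and $M(Y)=R[Y]\otimes V$ in the second.

For normal $N$, the next statement is the Hochschild--Serre spectral sequence. For commensurated subgroups, related spectral sequences and K\"unneth formulas are due to Kropholler \cite{Kr} and Margolis \cite{Ma}.

\begin{propo}\label{spectral} Let $N$ be of type $FP_m$ over $R$. There is a first quadrant spectral sequence converging to $H^*(G;M)$ such that
$$E_2^{ab}=\HH^a\big(H^b(N;M(N))\big)\qquad\mbox{for }b\leq m.$$
Its edge map $H^j(G;M)\to E_1^{0j}=H^j(N;M)$ is the restriction.
\end{propo}

For $b\leq m$ the functor $H^b(N;\cdot)$ commutes with direct sums, since a cochain on a finitely generated module involves only finitely many summands. It always commutes with products. So $H^b(N;M(N))$ is $D^b\otimes V$ when $M=kG\otimes V$, which gives \ref{free}, and it is $\prod_ID^b$ when $M=B_I$.

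\pf{Proof of \ref{spectral}}
The modules $R[T^{a+1}]$, with the usual boundary, form a resolution of $R$. This gives a spectral sequence with $E_1^{ab}=Ext^b_{RG}(R[T^{a+1}],M)$, converging to $H^*(G;M)$ and with the stated edge map (compare \cite{Br}, VII.7). By Shapiro's lemma, an element of $E_1^{ab}$ is a family of classes
$$u_\sigma\in H^b(G_\sigma;M),\quad\sigma\in T^{a+1},\qquad\mbox{with}\quad g_*u_\sigma=u_{g\sigma}.$$
The differential $d_1$ is the alternating sum of restrictions. Fix $b\leq m$.

Let $H$ be commensurable with $N$. Each coset $Hg=g(g^{-1}Hg)$ meets finitely many left cosets of $N$, and each coset $gN=(gNg^{-1})g$ meets finitely many right cosets of $H$. Hence $M=\bigoplus_{Hg}M(Hg)$ as an $H$-module. As $H$ is of type $FP_m$,
\begin{equation}\label{split}
H^b(H;M)=\bigoplus_{Hg}H^b(H;M(Hg)).
\end{equation}
Put $W_H=H^b(H;M(H))$. If $H'\leq H$ has finite index, then $M(H)$ is induced, and so coinduced, from $M(H')$. Restriction to $H'$ followed by the projection $M(H)\to M(H')$ is therefore an isomorphism $W_H\to W_{H'}$. These isomorphisms are transitive, and they identify all the $W_H$ with $W=W_N$.

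Given $u\in E_1^{ab}$, let $\alpha(\sigma)\in W$ be the component of $u_\sigma$ in $H^b(G_\sigma;M(G_\sigma))$. The map $(g^{-1})_*$ carries $H^b(G_\sigma;M(G_\sigma g))$ isomorphically onto $H^b(G_{g^{-1}\sigma};M(G_{g^{-1}\sigma}))$. So the components of $u_\sigma$ in (\ref{split}) correspond bijectively to the values of $\alpha$ on the orbit of $\sigma$. It follows that $u\mapsto\alpha$ is an isomorphism $E_1^{ab}\to{\cal C}^a(W)$.

If $\tau$ is a face of $\sigma$, then $G_\sigma\subset G_\tau$. The component in $M(G_\sigma)$ of the restriction of $u_\tau$ depends only on the component of $u_\tau$ in $M(G_\tau)$, and equals $\alpha(\tau)$ under our identifications. Thus $d_1$ corresponds to $\delta$. \fin

\section{Pushing cycles to infinity}

It remains to prove \ref{step}. The spectral sequence says nothing about the row $m+1$. This row is dealt with by the following statement, in which Poincar\'e duality plays no part.

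\begin{propo}\label{push} Let $m\geq1$, and let $G$ be of type $FP_{m+1}$ over $R$ with $H^{m+1}(G;RG)=0$. Let $N$ be a commensurated subgroup of infinite index and of type $FP_m$ over $R$. Then, for every set $I$, the restriction
$$H^{m+1}(G;B_I)\longrightarrow H^{m+1}(N;B_I)$$
is zero.
\end{propo}

\subsection{Proof of \ref{push} $\Longrightarrow$ \ref{step}}

Put $j=n-m$, so that $j\leq m+1$ and $j<n$. Apply \ref{spectral} to $M=B_I$. By $(\ast)$, all the terms $E_2^{ab}$ with $a+b=j$ and $b\leq m$ vanish. If $j\leq m$, this gives $H^j(G;B_I)=0$.

If $j=m+1$, only $E_2^{0j}$ may be non-zero in total degree $j$, so the restriction $H^j(G;B_I)\to H^j(N;B_I)$ is injective. Since $j<n$ we have $H^{m+1}(G;RG)=0$, and this restriction is zero by \ref{push}. Again $H^j(G;B_I)=0$. In both cases \ref{criterion} shows that $N$ is of type $FP_{m+1}$. \fin

\subsection{Moving cycles to a neighbouring coset}

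Assume the hypotheses of \ref{push}, and let $S$ be a finite symmetric generating set of $G$. Let $C_*$ be a free $RG$-resolution of $R$, finitely generated in degrees $\leq m+1$, with fixed bases. For $Y\subset G$ let $C_j(Y)$ be the $R$-span of the elements $ge$, where $g\in Y$ and $e$ is a basis element of $C_j$.

Let $P_*$ be a free $RN$-resolution of $R$, finitely generated in degrees $\leq m$, and let $\varphi:P_*\to C_*$ be an $RN$-chain map lifting the identity. Put
$$Z=Ker(P_m\to P_{m-1}),\qquad A=\varphi(Z)\subset C_m.$$
As $A$ is an $RN$-submodule, $gA$ depends only on the coset $gN$. We think of $gA$ as the $m$-cycles of this coset. The module $Z$ is not known to be finitely generated. Nevertheless all its elements can be moved at once, by a homotopy of the type used in \cite{BR}.

\begin{lem}\label{move} There is a finite set $F\subset G$ such that $A\subset C_m(NF)$ and
$$A\ \subset\ sA+\partial C_{m+1}(NF)\qquad\mbox{for every }s\in S.$$
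\end{lem}

\pf{Proof}
The first inclusion holds for $F$ large, because $P_m$ is finitely generated. Fix $s\in S$ and put $H=N\cap sNs^{-1}$. Let $P^s_*$ be the complex $P_*$ on which $h\in sNs^{-1}$ acts as $s^{-1}hs$. The map $\varphi^s(x)=s\varphi(x)$ is an $sNs^{-1}$-equivariant chain map $P^s_*\to C_*$.

The three complexes $P_*$, $P_*^s$ and $C_*$ are free $RH$-resolutions of $R$. So there are an $RH$-chain map $\theta:P_*\to P^s_*$ and an $RH$-homotopy $\tau:P_*\to C_{*+1}$ with
$$\varphi-\varphi^s\theta=\partial\tau+\tau\partial.$$
For $z\in Z$ we have $\theta(z)\in Z$ and $\varphi(z)=s\varphi(\theta z)+\partial\tau(z)$. Since $H$ has finite index in $N$, the module $P_m$ is finitely generated over $RH$. Hence $\tau(P_m)\subset C_{m+1}(NF)$ for $F$ large enough. \fin

\subsection{Proof of \ref{push}}

Let $f:C_{m+1}\to B_I$ be a $G$-equivariant cocycle, with coordinates $f_i:C_{m+1}\to RG$. There is a finite set $F_1\subset G$ such that $f_i(e)\in R[F_1N]$ for every $i\in I$ and every basis element $e$ of $C_{m+1}$. As $H^{m+1}(G;RG)=0$, we can write $f_i=c_i\partial$ with $c_i:C_m\to RG$ equivariant. We have no uniform control on the supports of the $c_i$. We will obtain such a control for their restrictions to $A$.

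Let $\gamma_i(x)\in R$ be the coefficient of $1$ in $c_i(x)$, so that
\begin{equation}\label{coeff}
c_i(x)=\sum_{g\in G}\gamma_i(g^{-1}x)\,g.
\end{equation}
For a basis element $e$ of $C_m$, the number $\gamma_i(ge)$ is the coefficient of $g^{-1}$ in $c_i(e)$. For a basis element $e$ of $C_{m+1}$, the number $\gamma_i(\partial(ge))$ is the coefficient of $g^{-1}$ in $f_i(e)$. Therefore:\\
\\
1. For each $i$ there is a finite set $K_i\subset G$ such that $\gamma_i$ vanishes on $C_m(G\setminus K_i)$.\\
2. For all $i$, $\gamma_i$ vanishes on $\partial C_{m+1}(G\setminus NF_1^{-1})$.\\

Take $F$ as in \ref{move}. Call a coset $gN$ {\it bad} if $gNF$ meets $NF_1^{-1}$. The bad cosets lie in $NF_1^{-1}F^{-1}N$, so there are finitely many of them, because $N$ is commensurated. They do not depend on $i$. By \ref{move} we have $gA\subset gsA+\partial C_{m+1}(gNF)$. So property 2 gives, for $s\in S$ and $gN$ not bad,
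\begin{equation}\label{back}
\gamma_i(gsA)=0\quad\Longrightarrow\quad\gamma_i(gA)=0.
\end{equation}

Make $T$ into a graph by joining $gN$ to $gsN$, for all $g\in G$ and $s\in S$. This graph is infinite and connected. It is locally finite, since the neighbours of $gN$ lie in $gNSN$. Removing the bad vertices thus leaves finitely many components. Let $\Omega$ be the set consisting of the bad vertices and of the vertices of the finite components. It is finite and independent of $i$. We claim that
\begin{equation}\label{uniform}
\gamma_i(gA)=0\qquad\mbox{for all $i\in I$ and all $gN\notin\Omega$.}
\end{equation}
Fix $i$. We have $hA\subset C_m(hNF)$, and $hNF$ meets $K_i$ for only finitely many cosets $hN$. By property 1, $\gamma_i(hA)=0$ for all the other cosets. If $gN\notin\Omega$, its component is infinite, so it contains such a coset $hN$. Join $gN$ to $hN$ by a path without bad vertices. Applying (\ref{back}) along this path, starting from the end $hN$, we obtain (\ref{uniform}).

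Let $Y=\{g\in G\,|\,g^{-1}N\in\Omega\}$. By (\ref{coeff}) and (\ref{uniform}), $c_i(A)\subset R[Y]$ for every $i$. The set $Y$ is a finite union of right cosets of $N$. Hence the coordinate projection $\pi:RG\to R[Y]$ is $RN$-linear, and $\prod_IR[Y]\subset B_I$. Define an $RN$-linear map
$$c=(\pi c_i\varphi)_{i\in I}:P_m\longrightarrow B_I.$$
For $y\in P_{m+1}$ we have $\varphi(\partial y)\in A$, so that
$$f_i(\varphi y)=c_i(\varphi\partial y)=\pi c_i(\varphi\partial y).$$
Thus $f\varphi=c\,\partial$. The cocycle $f\varphi$ represents the restriction to $N$ of the class of $f$, and we have shown that it is a coboundary. This proves \ref{push}, hence \ref{step} and our main results \ref{main}, \ref{three} and \ref{integral}. \fin

\end{document}
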